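\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbf T}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fa}{\mathfrak a}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cU}{\mathcal U}
\newcommand{\cD}{\mathcal D}
\newcommand{\cX}{\mathcal X}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\dist}{dist}

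\begin{document}

\title{Tame spectral sets multi-tile by a lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 42B10, 52C22.}
\keywords{Spectral set, Fuglede's conjecture, multi-tiling, orthogonal exponentials}

\begin{abstract}
Let $\Omega\subset\R^d$ be a bounded tame set, for instance a finite union of polytopes, a semialgebraic set or a subanalytic set. We prove that if $L^2(\Omega)$ has an orthogonal basis of exponentials, then the translates of $\Omega$ by some lattice cover almost every point the same number of times. Thus, for such sets, the spectral-to-tiling half of Fuglede's conjecture becomes true in every dimension once a finite multiplicity is allowed. More precisely, $\Omega$ multi-tiles by a lattice if and only if it has an orthogonal family of exponentials of positive density.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

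A bounded measurable set $\Omega\subset\R^d$ of positive measure is \emph{spectral} if the functions $e^{2\pi i\ip{\lambda}{x}}$, with $\lambda$ in some set $\Lambda$, are an orthogonal basis of $L^2(\Omega)$. The set $\Lambda$ is then a \emph{spectrum}. Fuglede \cite{Fug74} showed that a lattice is a spectrum of $\Omega$ exactly when $\Omega$ tiles by the dual lattice. He conjectured that spectral sets and translational tiles are the same.

\medskip

This is true for convex bodies \cite{LM22}, but not in general. Tao \cite{Tao04} found a spectral set in $\R^5$ which does not tile. Both implications are now known to fail for $d\ge3$ \cite{KM06,FMM06} and, by a preprint of Zhang \cite{Zha26}, for $d=2$.

\medskip

Jorgensen and Pedersen \cite{JP98} extended the theory to singular measures. {\L}aba and Wang \cite{LW02} on the line, and Dutkay, Haussermann and Lai \cite{DHL19} in all dimensions, proved that a self-affine measure is spectral when it comes from a Hadamard triple, that is, from an expanding integer matrix and two sets of integer digits which produce a complex Hadamard matrix. In these theorems a lattice is part of the hypothesis. A lattice is also built into the counterexamples above, which are finite unions of unit cubes centered at points of $\Z^d$. One would like to know the converse: \emph{does spectrality force a lattice to be present?} For absolutely continuous measures this is a question about spectral sets, by \cite{DL14}. We answer it, in all dimensions, for the class of sets defined below.

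\begin{definition}
A set $\Omega\subset\R^d$ \emph{multi-tiles by a lattice} if there are a full-rank lattice $L$ and an integer $k\ge1$ such that $\sum_{l\in L}1_\Omega(x-l)=k$ for almost every $x$.
\end{definition}

\begin{definition}
Fix an o-minimal expansion of the real field \cite{vdD98}. A set is \emph{tame} if it is definable in this structure. Finite unions of polytopes and semialgebraic sets are always tame. For a suitable structure, so are all bounded subanalytic sets \cite{DM96}. No convexity or connectedness is assumed.
\end{definition}

\begin{theorem}\label{thmain}
Every bounded tame spectral set in $\R^d$ multi-tiles by a lattice.
\end{theorem}

By the counterexamples, one cannot take $k=1$. Theorem \ref{thmain} is part of the following equivalence, which is a corrected form of Fuglede's conjecture. Call $\Lambda$ \emph{orthogonal} for $\Omega$ if its exponentials are mutually orthogonal in $L^2(\Omega)$.

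\begin{theorem}\label{thequiv}
For a bounded tame set $\Omega\subset\R^d$ of positive measure, the following are equivalent.
\begin{enumerate}
\item[(i)] For some $c>0$ and arbitrarily large $R$, the cube $[0,R]^d$ contains an orthogonal set with at least $cR^d$ points.
\item[(ii)] Up to a null set, $\Omega$ is a finite disjoint union of measurable sets which have a common spectrum.
\item[(iii)] $\Omega$ multi-tiles by a lattice.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{corprod}
Let $\Omega\subset\R^d$ be bounded and tame. If $\Omega\times\Sigma$ is spectral for some bounded measurable $\Sigma\subset\R^{d'}$, then $\Omega$ multi-tiles by a lattice.
\end{corollary}

For $d=1$, Theorem \ref{thmain} follows from the periodicity of spectra, due to Bose and Madan \cite{BM11} for unions of intervals and to Iosevich and Kolountzakis \cite{IK13} for bounded sets. For $d>1$ spectra need not be periodic, even for the cube. Lev and Matolcsi \cite{LM22} proved that a spectral set admits a weak tiling, in which the translates are weighted by a positive measure. That result provides neither integer weights nor a lattice. The closest result to ours, which extends \cite{KP02,GL17}, is due to Lev and Liu.

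\begin{theorem}[\cite{LL21}]
A spectral polytope in $\R^d$, convex or not, can be cut into finitely many polytopes which can be rearranged by translations to form a cube.
\end{theorem}

Multi-tiling by a lattice is a strictly stronger conclusion, because it imposes rationality conditions on the faces. For example, the regular octagon can be rearranged into a square, but it fails Bolle's criterion \cite{Bol94} for lattice multi-tiling.

\medskip

Our proof has two parts. In Section 3 we show that, after passing to a limit, the orthogonality relations reduce to finitely many trigonometric equations, each of them imposed on a subspace. This is a version for curved boundaries of the weak limit and flag methods of \cite{GL17,LL21}. It is the only step which needs $\Omega$ to be tame, and we do not know whether Theorem \ref{thmain} holds for all bounded measurable sets when $d>1$.

The second part shows that these equations are satisfied on a lattice. We do not look for the lattice inside $\Lambda-\Lambda$. Instead, we map $\Lambda$ onto a Zariski dense subset of a subvariety of a complex torus, and let this variety degenerate at infinity to a subtorus. As with the invariant subspaces in \cite{DHL19}, $\Lambda$ may split along a subspace into fibers that move separately. Section 4 controls these subspaces with Ax's theorem. Section 5 makes the degenerations along different subspaces compatible, using the multidimensional Szemer\'edi theorem and Gallai's theorem. The degenerations follow the theory of logarithmic limit sets of Bergman \cite{Ber71} and Bieri and Groves \cite{BG84}. Similar tools have been applied to the solvability of exponential sums equations by Zilber \cite{Zil02} and Gallinaro \cite{Gal23}, and Szemer\'edi's theorem was applied to one-dimensional spectra in \cite{BM11}.

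\section{Preliminaries}

Put $e(t)=e^{2\pi it}$. For a compactly supported measure $g$, scalar or vector valued, let $\widehat g(\xi)=\int e(\ip{\xi}{x})\,dg(x)$. Here $\xi\in\C^d$ and the pairing is bilinear. We write $B_r$ for the open ball of radius $r$ about $0$, and $\cH^k$ for Hausdorff measure.

\subsection*{Tame chains}
We use cell decomposition, dimension theory and definable choice \cite{vdD98,DM96}. In particular, if $M$ is tame of dimension $k$, then $\dim(\overline M\setminus M)<k$. By the Cauchy--Crofton formula (see \cite{YC04}),
\begin{equation}\label{eqcrofton}
\cH^k(M\cap(z+B_r))\le Cr^k\qquad(z\in\R^d,\ r>0).
\end{equation}

A \emph{$k$-chain} is a vector measure $T=\tau\,\cH^k|_M$, where $M$ is a bounded tame $C^1$ submanifold of dimension $k$, and $\tau:M\to\bigwedge^k\R^d$ is on each component an integer multiple of a continuous unit tangent $k$-vector. A compact tame set has a tame triangulation by a $C^1$ map, compatible with any finite family of tame subsets \cite{CP18}. So Stokes' formula holds, the boundary $\partial T$ is a $(k-1)$-chain, and
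\begin{equation}\label{eqstokes}
\widehat{\partial T}(\xi)=2\pi i\,\xi\lrcorner\,\widehat T(\xi).
\end{equation}
If $v$ is tangent to $M$ at every point, then $v\wedge\widehat T=0$, and \eqref{eqstokes} gives
\begin{equation}\label{eqstokes2}
v\wedge\widehat{\partial T}(\xi)=2\pi i\ip{\xi}{v}\,\widehat T(\xi).
\end{equation}

\subsection*{Large sets}
The upper Banach density of $S\subset\R^n$ is
$$\limsup_{R\to\infty}\ \sup_z R^{-n}|S\cap(z+[0,R]^n)|.$$
We call $A\subset\R^n$ \emph{large} if $A+B_\epsilon$ has positive upper Banach density. This does not depend on $\epsilon$. If a finite union is large then one of its terms is large, and surjective linear maps send large sets to large sets.

Let $\phi$ be any map from a large set to an algebraic variety. There is a large subset $A$ for which the Zariski closure of $\phi(A)$ is minimal. All large subsets of $A$ then give the same closure, and this closure is irreducible. We say that $\phi$ is \emph{stable} on $A$.

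\begin{lemma}\label{lemsz}
Let $A\subset\R^d$ be large, $F$ a finite set, and $\cD\subset(\R^d)^F$ a subspace containing the constant maps. For every $\epsilon>0$, the set of $\xi\in\cD$ such that $\dist(\xi_x,A)<\epsilon$ for all $x\in F$ has positive upper Banach density in $\cD$.
\end{lemma}

\begin{proof}
Let $S\subset\R^n$ be open with upper Banach density greater than $4\alpha>0$, and let $v_1,\dots,v_k\in\R^n$. We claim that
$$S'=\{(z,t)\in\R^{n+1}: z+tv_i\in S\text{ for all }i\}$$
has positive upper Banach density. By \cite{FK78}, there is $N$ such that every subset of $\{1,\dots,N\}^k$ of density at least $\alpha$ contains points $a,a+ce_1,\dots,a+ce_k$ with $c\ge1$. Given $R$, choose a cube $Q$, much larger than $R$, such that $S$ has density at least $2\alpha$ in all the translates $Q+t\sum m_iv_i$ with $0\le t\le R$ and $1\le m_i\le N$. For a proportion at least $\alpha$ of the points $(z,t)\in Q\times[0,R]$, the set $\{m:z+t\sum m_iv_i\in S\}$ has density at least $\alpha$. Hence, for one pair $(a,c)$, a proportion at least $\alpha N^{-k-1}$ of them satisfy $(z+t\sum a_iv_i,ct)\in S'$. This linear map has Jacobian $c\ge1$. So $S'$ has density bounded below in $3Q\times[0,NR]$, which proves the claim.

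Write the elements of $\cD$ as $\xi_x=z+\sum_{j\le l}t_jv^j_x$, where $v^1,\dots,v^l$ is a basis of a complement of the constants. Let $S_i$ be the set of $(z,t_1,\dots,t_i)$ such that $z+\sum_{j\le i}t_jv_x^j\in A+B_\epsilon$ for all $x$. Apply the claim to $S_i$ and the vectors $(v_x^{i+1},0)$, $x\in F$. The resulting set is contained in $S_{i+1}$, so the lemma follows by induction.
\end{proof}

\subsection*{Tori}
Let $U$ be a finite-dimensional real vector space, and let $\Gamma_U$ be a finitely generated group of linear functionals which spans the dual of $U$. Put
$$\ft=\Hom(\Gamma_U,\R),\qquad \ft_\Z=\Hom(\Gamma_U,\Z),\qquad \T=\Hom(\Gamma_U,\C^*).$$
We write $z^\gamma$ for the value of $z\in\T$ at $\gamma$. Define $\exp:\ft_\C\to\T$ by $(\exp y)^\gamma=e(y(\gamma))$, and $\Log:\T\to\ft$ by $\Log\exp y=\operatorname{Im}y$. The space $U$ is a subspace of $\ft$, and it is dense in $\ft/\ft_\Z$ by Kronecker's theorem. Let $N\subset\Gamma_U\otimes\R$ be the annihilator of $U$. For $\kappa\in\Gamma_U\otimes\R$, let $\omega_\kappa$ be the $1$-form on $\T$ which pulls back to $d(y(\kappa))$. We add a subscript $U$ to these objects when necessary.

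A rational subspace $\fs\subset\ft$ is \emph{transversal} if $\fs+U=\ft$. Put
$$G(\fs)=U\cap(\fs+\ft_\Z).$$
This is the kernel of the homomorphism $U\to\ft/(\fs+\ft_\Z)$, which has dense image. It follows that
\begin{equation}\label{eqtrans}
\fs\text{ is transversal}\iff U/G(\fs)\text{ is compact}\iff G(\fs)\text{ spans }U.
\end{equation}

\begin{lemma}\label{lemcorner}
Let $X\subset U$ be large, and let $\T'$ be another complex torus. Let $\cX\subset\T\times\T'$ be an irreducible variety whose projection to $\T$ contains $\exp X$. There are a rational subspace $\tilde\fr\subset\ft\times\ft'$, whose projection $\fr\subset\ft$ is transversal, and a nonempty open cone in $\tilde\fr$, with the following property. Every point of the cone is a limit $\lim_j j^{-1}\Log\zeta_j$ with $\zeta_j\in\cX$, and the $\zeta_j$ can be chosen outside any given countable union of proper subvarieties.
\end{lemma}

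\begin{proof}
Let $\cX_1\subset\T$ be the Zariski closure of the projection of $\cX$, and let $K=\{y\in\ft:\exp y\in\cX_1\}$. The image in $\ft/\ft_\Z$ of $K+(U\cap\overline{B_1})$ is compact. It has positive Haar measure, since otherwise unique ergodicity of the action of $U$ would show that $X$ is not large. So the real analytic set $K$ has an image of positive measure in $\ft/U$, and by Sard's theorem one of its strata maps submersively at some point. Complexifying this stratum, we see that the image of $\exp^{-1}\cX_1$ in $\ft_\C/U_\C$ has nonempty interior. By Sard's theorem on a resolution of $\cX_1$, this map has full rank at general points. Therefore the forms $\omega_\kappa$, for $\kappa$ in a basis of $N$, are independent at a general point of $\cX$.

Let $n=\dim\cX$. Add forms $\omega_\gamma$, for suitable characters $\gamma$ of $\T\times\T'$, to obtain $n$ forms whose wedge product $\eta$ is nonzero on $\cX$. Compactify the regular part of $\cX$ to a smooth projective variety with a simple normal crossings boundary. The form $\eta$ has logarithmic poles, and its cohomology class is real. By Deligne \cite[\S3.2]{Del71}, the logarithmic $n$-forms inject into $H^n$, with image the step $F^n$ of the Hodge filtration. Moreover, a form with zero residue at all the points where $n$ boundary components meet has its class in the step $W_{2n-1}$ of the weight filtration. Since $F^n\cap\overline{F^n}\cap W_{2n-1}=0$, the form $\eta$ has a nonzero residue at such a point.

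Take local coordinates $x_1,\dots,x_n$ there which define the boundary. Each character $\gamma$ equals $x^{a(\gamma)}$ times a unit, with $a(\gamma)\in\Z^n$. Up to a constant, the residue of $\eta$ is the determinant of the corresponding vectors $a(\cdot)$. So the linear extension of $a$ is injective on $N$. Let $a^*:\R^n\to\ft\times\ft'$ be its transpose, and put $\tilde\fr=a^*(\R^n)$. Injectivity on $N$ means that $\fr+U=\ft$. If $h\in\R_{>0}^n$ and the points $\zeta_j$ satisfy $|x_i|\asymp e^{-2\pi jh_i}$, then $j^{-1}\Log\zeta_j\to a^*(h)$. Such points fill open sets, so they can avoid countably many proper subvarieties.
\end{proof}

We shall also need the following theorem.

\begin{theorem}[Ax {\cite[Theorem 3]{Ax71}}]\label{thax}
Let $\Delta$ be a set of derivations of a field $K$ of characteristic zero, with field of common constants $C$. Suppose that $y_1,\dots,y_k\in K$ are $\Q$-linearly independent modulo $C$, and that $z_1,\dots,z_k\in K^*$ satisfy $\partial z_i/z_i=\partial y_i$ for all $\partial\in\Delta$. Then
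$$\operatorname{trdeg}_CC(y_1,\dots,y_k,z_1,\dots,z_k)\ge k+\rank(\partial y_i)_{\partial\in\Delta,\ i\le k}.$$
\end{theorem}

\section{Reduction to trigonometric equations}

\begin{definition}
A \emph{system} is a finite set $\cE$ of pairs $(V,E)$, where $V\subset\R^d$ is a subspace and $E(\xi)=\sum_ac_ae(\ip{\xi}{a})$ is a finite sum with frequencies $a\in\R^d$. Its solution set is
$$Z(\cE)=\{\xi\in\C^d: E(\xi)=0\text{ for all }(V,E)\in\cE\text{ such that }\xi\perp V\}.$$
\end{definition}

The aim of this section is the following result.

\begin{theorem}\label{thred}
If $\Omega$ satisfies condition \textup{(i)} of Theorem \ref{thequiv}, then there are a system $\cE$ and a large set $\Lambda\subset\R^d$ such that $\Lambda-\Lambda\subset Z(\cE)$ and $\widehat{1_\Omega}=0$ on $Z(\cE)\setminus\{0\}$.
\end{theorem}

Orthogonal sets are uniformly separated, and they form a compact space under local convergence. Translate the sets in (i) by a uniformly random point of $-[0,R]^d$ and take a weak limit. We obtain a stationary random orthogonal set $\Lambda$ of positive intensity. Define
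$$\sigma(S)=\mathbb E\,\#\{(\lambda,\mu)\in\Lambda^2:\ \mu\in[0,1)^d,\ \lambda-\mu\in S\},\qquad D=\operatorname{supp}\sigma .$$
Then $\widehat{1_\Omega}=0$ on $D\setminus\{0\}$, and almost surely $\Lambda-\Lambda\subset D$. The measure $\sigma$ is symmetric, translation bounded and positive definite. So its Fourier transform is a positive tempered measure $\nu$. We call a measure $g$ \emph{null} if $\widehat g=0$ on $D$.

\begin{lemma}\label{lemenergy}
Let $M$ be a bounded tame $C^1$ manifold of dimension $k$, let $\tau$ be a bounded continuous real vector function on $M$, and put $g=\tau\,\cH^k|_M$. The limit
$$\cQ(g)=\lim_{R\to\infty}R^{k-d}\int|\widehat g(\xi)|^2e^{-\pi|\xi|^2/R^2}\,d\sigma(\xi)$$
exists, and
$$\cQ(g)=\int\!\!\int_{M\cap(M-t)}\ip{\tau(x)}{\tau(x+t)}\,d\cH^k(x)\,d\nu(t).$$
If $M$ lies in finitely many parallel $k$-planes and $\cQ(g)=0$, then $g$ is null.
\end{lemma}

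\begin{proof}
The expression under the limit equals
$$\int\!\!\int_M\ip{\tau(x)}{I_R(x+t)}\,d\cH^k(x)\,d\nu(t),\quad I_R(z)=R^k\!\int_M\tau(y)e^{-\pi R^2|y-z|^2}d\cH^k(y).$$
By \eqref{eqcrofton}, $|I_R(z)|\le Ce^{-\dist(z,M)^2}$ for $R\ge1$. Also $I_R(z)$ tends to $\tau(z)$ on $M$ and to $0$ outside $\overline M$. Since $\cH^k(\overline M\setminus M)=0$, the formula follows by dominated convergence.

Now let $M\subset J+V$, with $J$ finite and $\dim V=k$, and suppose that $\widehat g(\xi)\ne0$ for some $\xi\in D$. Write $g=\sum_{a\in J}g_a$ with $g_a$ carried by $a+V$. For $u\in V^\perp$ we have $\widehat g(\eta+u)=\sum_ae(\ip{u}{a})\widehat{g_a}(\eta)$. Thus, for small $\epsilon$, the function $|\widehat g|$ is bounded below on $\xi+\mathcal N+B_\epsilon$, where
$$\mathcal N=\{u\in V^\perp:\dist(\ip{u}{a},\Z)<\epsilon\text{ for all }a\in J\}.$$
Let $\mathcal F$ be the event that $\Lambda$ meets both $B_{\epsilon/2}$ and $\xi+B_{\epsilon/2}$. It has positive probability because $\xi\in D$. The probability that both $\Lambda$ and $\Lambda-u$ belong to $\mathcal F$ is at most $C\sigma(\xi+u+B_\epsilon)$.

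Let $V^\perp$ act on the product of the probability space with $(\R/\Z)^J$, by translations on the first factor and by the rotations $(\ip{u}{a})_{a\in J}$ on the second. The mean ergodic theorem, applied to $\mathcal F\times(0,\epsilon)^J$, gives
$$\int_{\mathcal N\cap B_R}\sigma(\xi+u+B_\epsilon)\,du\ge cR^{d-k}$$
for large $R$. Hence $\sigma(\xi+(\mathcal N\cap B_R)+B_\epsilon)\ge c'R^{d-k}$, and $\cQ(g)>0$.
\end{proof}

Let $T=\tau\,\cH^k|_M$ be a chain. For $x\in M$, let $V(x)$ be the space of vectors which are tangent to $M$ at all points near $x$. We have $V(y)\supset V(x)$ for $y$ near $x$, so $V(\cdot)$ is locally constant on a dense open tame subset of $M$. Replacing $M$ by this subset does not change $T$. Then $V(\cdot)$ takes finitely many values, and
$$T=\sum_VT_V,$$
where $T_V$ is the restriction of $T$ to $M_V=\{x:V(x)=V\}$.

Write $x\sim y$ if $M-x$ and $M-y$ coincide near $0$. This is a tame equivalence relation, and it preserves each $M_V$. Denote the class of $x$ by $[x]$.

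\begin{lemma}\label{lemslice}
Let $m=\dim V$. There is a finite set $J$ such that, for all $x\in M_V$, the class $[x]$ is an open subset of $x+J+V$. For bounded Borel functions $\phi$,
\begin{equation}\label{eqdisint}
\int_{M_V}\phi\,d\cH^k=\int_{M_V}\frac1{\cH^m([x])}\int_{[x]}\phi\,d\cH^m\,d\cH^k(x).
\end{equation}
\end{lemma}

\begin{proof}
Suppose that the tame set $\{y-x:x\in M_V,\ y\sim x\}$ is infinite modulo $V$. Then it contains a tame $C^1$ curve $t(s)$ with $t'(s)\notin V$ for all $s$. The set
$$\{(x,s):x\in M_V,\ x+t(s)\in M_V\}$$
has $k$-dimensional fibers over all $s$. So it contains an open set $O\times I\subset M_V\times\R$. For $s\in I$, the vector $t'(s)$ is tangent to $M$ at every point of $O+t(s)$, which is open in $M_V$. Thus $t'(s)\in V$, a contradiction. This gives $J$, which we may take symmetric. The classes are open in $x+J+V$ because $M_V$ is locally invariant under small translations in $V$.

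The right side of \eqref{eqdisint} is
$$\int_{J+V}\int_{M_V}1_{\{x\sim x+t\}}\frac{\phi(x+t)}{\cH^m([x])}\,d\cH^k(x)\,d\cH^m(t).$$
Substitute $y=x+t$, note that $[y]=[x]$, and integrate first in $t$. This gives the left side.
\end{proof}

\begin{proposition}\label{prnull}
For every null chain $T$ there is a system $\cE$ such that $D\subset Z(\cE)$ and $\widehat T=0$ on $Z(\cE)$.
\end{proposition}

\begin{proof}
For $x\in M_V$ put $g_x=\tau\,\cH^{\dim V}|_{[x]}$. For fixed $t$, all points of the tame set $M\cap(M-t)$, apart from a subset of dimension less than $k$, are interior to it relative to $M$. Such points satisfy $x\sim x+t$. Apply \eqref{eqdisint} to
$$\phi(y)=1_{\{y\sim y+t\}}\ip{\tau(y)}{\tau(y+t)}$$
and integrate with respect to $\nu$. Lemma \ref{lemenergy} gives
$$0=\cQ(T)=\sum_V\int_{M_V}\frac{\cQ(g_x)}{\cH^{\dim V}([x])}\,d\cH^k(x).$$
Since $\cQ\ge0$, the same lemma shows that $g_x$ is null for almost every $x$. By \eqref{eqdisint}, each $T_V$ is null. It is therefore enough to treat $T=T_V$, and we do this by induction on $k$.

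For $\xi\in\C^d$ with $\xi\perp V$,
$$\widehat{g_x}(\xi)=e(\ip{\xi}{x})\sum_{a\in J}c_a(x)e(\ip{\xi}{a}),$$
with vector coefficients $c_a(x)$. As $x$ runs over the points for which $g_x$ is null, the components of these sums span a finite-dimensional space of trigonometric polynomials. Let $E_1,\dots,E_l$ be a basis. The $E_i$ vanish on $D\cap V^\perp$. By \eqref{eqdisint}, $\widehat T(\xi)=0$ whenever $\xi\perp V$ and all $E_i(\xi)=0$.

Let $\cE$ consist of the pairs $(V,E_i)$ and, if $k>0$, of a system for $\partial T$, which is null by \eqref{eqstokes}. Then $D\subset Z(\cE)$. Let $\xi\in Z(\cE)$. If $\xi\perp V$ we have seen that $\widehat T(\xi)=0$. Otherwise $k>0$, and we use \eqref{eqstokes2} with $v\in V$ such that $\ip{\xi}{v}\ne0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thred}]
Regard the interior of $\Omega$ as a $d$-chain. By \eqref{eqstokes} its boundary is null. Let $\cE$ be the system that Proposition \ref{prnull} gives for the boundary. By \eqref{eqstokes2}, $\widehat{1_\Omega}=0$ on $Z(\cE)\setminus\{0\}$. By the ergodic theorem, the random set $\Lambda$ is large with positive probability, and almost surely $\Lambda-\Lambda\subset D\subset Z(\cE)$.
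\end{proof}

\section{Leaves and their degenerations}

The rest of the paper is devoted to the next theorem, in which $\Omega$ no longer appears.

\begin{theorem}\label{thcore}
Let $\cE$ be a system, and let $\Lambda\subset\R^d$ be a large set with $\Lambda-\Lambda\subset Z(\cE)$. Then the closure of $Z(\cE)$ in $\C^d$ contains a full-rank lattice of $\R^d$.
\end{theorem}

Let $\mathcal A$ consist of $0$ and the frequencies in $\cE$. Let $\mathcal B$ be a finite set containing a basis of each space $V$ in $\cE$. Let $\Gamma$ be the group generated by $\mathcal A$, $\mathcal B$ and $\Z^d$. For a subspace $U\subset\R^d$, let $\Gamma_U$ consist of the restrictions to $U$ of the functionals $\ip{\cdot}{\gamma}$, $\gamma\in\Gamma$. Then $\T_U$ is a subtorus of $\T=\T_{\R^d}$, and each $E$ in $\cE$ is a Laurent polynomial on $\T$.

\subsection*{The leaves}
Put $s=\#\mathcal A$ and $\mathbf m(z)=(z^a)_{a\in\mathcal A}$. In each coset of $U$ which meets $\Lambda$, choose points $\mu_1,\dots,\mu_s\in\Lambda$, not necessarily distinct, such that the vectors $\mathbf m(\exp\mu_i)$ span all the vectors $\mathbf m(\exp\lambda)$ with $\lambda\in\Lambda$ in that coset. For such $\lambda$, put
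$$w_U(\lambda)=\exp(\lambda-\mu_1)\in\T_U,\qquad p_U(\lambda)=(\exp\mu_1,\dots,\exp\mu_s)\in\T^s.$$
The label $p_U(\lambda)$ depends only on $\lambda+U$.

We say that $U$ is \emph{prepared} on a large set $A\subset\Lambda$ if the image of $A$ in $\R^d/U$ is uniformly discrete and $(w_U,p_U)$ is stable on $A$. This property passes to large subsets. In this situation let $W_U\subset\T_U\times\T^s$ be the Zariski closure of $(w_U,p_U)(A)$. Let $P_U$ be the closure of its projection to $\T^s$, and put $n=\dim W_U-\dim P_U$.

For $S\subset\Gamma_U\otimes\R$, let $\rho(S)$ be the rank of the forms $\omega_\kappa$, $\kappa\in S$, on the fiber of $W_U\to P_U$ at a general point of $W_U$. For a subgroup $H\subset\Gamma_U$ put $N(H)=N_U\cap(H\otimes\R)$. We call $H$ \emph{tight} if
$$\rho(H)=\rho(N(H)).$$

\begin{lemma}\label{lemleaves}
For $p$ outside a countable union of proper subvarieties of $P_U$, the fiber $Y\subset\T_U$ of $W_U$ over $p$ has the following properties.
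\begin{enumerate}
\item[(a)] $Y$ has pure dimension $n$. For all subgroups $H,H'\subset\Gamma_U$, the forms given by $H\cup N(H')$ have generic rank $\rho(H\cup N(H'))$ on each component of $Y$.
\item[(b)] For each basis of $\Gamma_U$ there is $C$, independent of $p$, such that the following holds in the corresponding coordinates. Any $n+1$ coordinates satisfy on $Y$ a nonzero polynomial of degree at most $C$. Outside the zero set of a nonzero polynomial of degree at most $C$, the projection of $Y$ to the first $n$ coordinates is an unramified covering with at most $C$ sheets, possibly none.
\item[(c)] $E(w/w')=0$ for all $w,w'\in Y$ and all $(V,E)\in\cE$ with $V\perp U$.
\end{enumerate}
\end{lemma}

\begin{proof}
A dense Zariski open subset of $W_U$ is dense in a general fiber, and a general fiber has pure dimension $n$. This gives (a), as there are countably many subgroups. For (b), take a relation between the $n+1$ coordinates over the function field of $P_U$, and use the fact that $W_U\to(\C^*)^n\times P_U$ is a finite unramified covering, possibly empty, over a dense Zariski open set.

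For (c), write $p=(p_1,\dots,p_s)$ and $z=wp_1$. Since $\Lambda-\Lambda\subset Z(\cE)$, we have $E(p_i/z)=0$ on $W_U$. On a dense open subset of $W_U$, the vector $\mathbf m(z)$ lies in the span of the $\mathbf m(p_i)$, because this holds at the Zariski dense set of points coming from $A$. Now $E(z/z')$ is linear in $\mathbf m(z)$. So it vanishes for any two points of this open subset with the same $p$, and (c) follows by continuity.
\end{proof}

We call these fibers the \emph{leaves} of $U$. The next lemma shows that tight subgroups split $\Lambda$ along smaller subspaces.

\begin{lemma}\label{lemtight}
Let $U$ be prepared on $A$, and let $H\subset\Gamma_U$ be tight. Then $U'=U\cap H^\perp$ is prepared on a large subset of $A$.
\end{lemma}

\begin{proof}
Let $W_H$ be the closure of the image of $W_U$ under $(w,p)\mapsto(w|_H,p)$. The forms given by $H$ span the cotangent spaces of its fibers over $P_U$. By tightness, on a dense open subset of $W_H$ the fibers are smooth and have no nonzero tangent vector annihilated by $N(H)$. By stability, we may assume that $A$ is mapped into this subset.

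The space $U/U'$ embeds in $\Hom(H,\R)$ and is annihilated by $N(H)$. Hence, for $\lambda\in A$ and $\lambda'\in A\cap(\lambda+U)$, the class of $\lambda'-\lambda$ is an isolated point of
$$\{\eta\in U/U':\ (w_U(\lambda)|_H\cdot\exp\eta,\ p_U(\lambda))\in W_H\}.$$
The parameters $w_U(\lambda)$ and $p_U(\lambda)$ lie in a compact torus. By uniform finiteness for bounded subanalytic families \cite{DM96}, the number of isolated points in the unit ball is bounded independently of $\lambda$. Since $A$ is uniformly discrete modulo $U$, its image in $\R^d/U'$ has a bounded number of points in each ball of radius $1/2$. So this image is a finite union of uniformly discrete sets. Choose one whose preimage in $A$ is large, and shrink the preimage to make $(w_{U'},p_{U'})$ stable.
\end{proof}

We now construct a finite family $\cU$ of nonzero subspaces, all prepared on one large set $A$. Start with $\R^d$. Suppose that $U$ has been included. For each $b\in\mathcal B$ with $b\not\perp U$ whose image in $\Gamma_U$ lies in some tight subgroup, choose such a subgroup $H_{U,b}$ of minimal rank. Include $U\cap H_{U,b}^\perp$ if it is nonzero, shrinking $A$ by Lemma \ref{lemtight}. Shrinking $A$ does not change the varieties already defined. The new spaces are proper subspaces of $U$, so the process stops.

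\begin{lemma}\label{lemax}
Let $U\in\cU$ and suppose that $\rho(N_U)=\dim N_U$. Let $b\in\mathcal B$, $b\not\perp U$, and let $H'\subset\Gamma_U$ be a subgroup containing the image of $b$. If $\omega_b$ lies in the span of the forms $\omega_\kappa$, $\kappa\in N(H')$, on an open piece of a leaf, then $H_{U,b}$ is defined and $H_{U,b}\subset H'\otimes\Q$.
\end{lemma}

\begin{proof}
Let $K$ be the field of meromorphic functions on a small ball in the regular part of that piece. Choose branches $y_\gamma$ of $\log w^\gamma$, linear in $\gamma$. Let $\Delta$ consist of the meromorphic vector fields which annihilate $y_\kappa$ for all $\kappa\in N(H')$, and let $C$ be their field of constants. Put $H=\{\gamma\in H':y_\gamma\in C\}$. Then $b\in H$, and $H'/H$ is free. Let $\gamma_1,\dots,\gamma_k$ represent a basis of it. We have
\begin{align*}
\rank(\partial y_{\gamma_i})&=\rho(H')-\dim N(H'),\\
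\operatorname{trdeg}_CC(y_{\gamma_1},\dots,y_{\gamma_k})&\le k-\dim N(H')+\dim N(H),\\
\operatorname{trdeg}_CC(w^{\gamma_1},\dots,w^{\gamma_k})&\le\rho(H')-\rho(H).
\end{align*}
The second line holds because $y_\kappa\in C$ for $\kappa\in N(H')$. The third holds because $\rho(H)$ is the transcendence degree over $\C$ of the functions $w^\gamma$, $\gamma\in H$, and likewise for $H'$. Theorem \ref{thax} gives $\rho(H)\le\dim N(H)=\rho(N(H))$. So $H$ is tight, and $H_{U,b}$ is defined.

The forms given by a basis of $N_U$ are independent over $K$. So the $K$-spans of the forms given by $N(H)$ and by $N(H_{U,b})$ intersect in the span of those given by $N(H\cap H_{U,b})$. Hence $H\cap H_{U,b}$ is tight. By minimality it has the same rank as $H_{U,b}$.
\end{proof}

\subsection*{The degenerations}
Fix $U\in\cU$. A rational subspace $\fs\subset\ft_U$ of dimension $n$ is \emph{asymptotic} if there are an integer $q\ge1$, leaves $Y_j$, points $t_j\in\T_U$ and holomorphic maps
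$$g_j:\{x\in\fs_\C:|\operatorname{Im}x|<1\}\to(\ft_U)_\C,$$
periodic under $q(\fs\cap\ft_{U,\Z})$ and tending uniformly to $0$, such that
\begin{equation}\label{eqasym}
t_j\exp(x+g_j(x))\in Y_j\quad\text{for all }x.
\end{equation}

\begin{lemma}\label{lemtrop}
There are a finite set $\mathcal S_U$ of asymptotic subspaces and an integer $C_U$ with the following property. Given leaves $Y_j$ and numbers $R_j\to\infty$, after passing to a subsequence there are at most $C_U$ affine subspaces, with directions in $\mathcal S_U$, whose union contains every limit of a sequence $R_j^{-1}\Log w_j$ with $w_j\in Y_j$.
\end{lemma}

\begin{proof}
Pass to a subsequence along which the sets $R_j^{-1}\Log Y_j$ converge, in the sense of Kuratowski, to a closed set $\mathcal T$. At a zero in the torus of a polynomial of bounded degree, two nonzero terms have comparable modulus. So the image under $\Log$ of the zero set lies within a bounded distance of a bounded number of hyperplanes, whose normals are integer vectors of bounded size.

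Apply this to the relations in Lemma \ref{lemleaves}(b), and pass to a further subsequence. We find that the projection of $\mathcal T$ to any $n+1$ coordinates lies in a bounded number of such hyperplanes. Hence $\mathcal T$ is covered by a bounded number of affine subspaces $\Pi_l$ of dimension at most $n$, with rational directions from a fixed finite list. Enlarging them, we may assume that they have dimension $n$.

The points of $\mathcal T$ near which $\mathcal T$ lies in a single $\Pi_l$ are dense in $\mathcal T$. It is therefore enough to show that the direction $\fs$ of such a $\Pi_l$ is asymptotic. Choose a basis of $\Gamma_U$, depending only on $\fs$, in which $\fs=\R^n\times\{0\}$. Let $(h',h'')$ be the point in question. Take balls $B',B''$ about $h',h''$ such that $\mathcal T\cap(\overline{B'}\times\overline{B''})\subset\overline{B'}\times\{h''\}$, and put
$$Y_j'=Y_j\cap\Log^{-1}(R_j(B'\times B'')).$$
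For large $j$ this set is nonempty, and the second component of $\Log$ is $R_jh''+o(R_j)$ uniformly on it. So $Y_j'$ projects properly to $\Log^{-1}(R_jB')\subset(\C^*)^n$. The fibers are compact analytic subsets of a torus, hence finite. As $Y_j'$ has pure dimension $n$, the projection is onto.

By Lemma \ref{lemleaves}(b) and the first paragraph, $R_jB'$ contains a ball of radius $cR_j$ above which this projection is an unramified covering with at most $C$ sheets. On the tube over this ball we obtain a holomorphic section $x\mapsto\exp(x,f_j(x))$, periodic under $q\Z^n$ with $q=C!$. The harmonic map $\operatorname{Im}f_j$ has oscillation $o(R_j)$. So $\nabla f_j\to0$ uniformly on any central tube of fixed width. The increments of $f_j$ under $q\Z^n$ are integer vectors, so they vanish for large $j$. After translating the center of the tube to $0$, the maps $g_j=(0,f_j-f_j(0))$ satisfy \eqref{eqasym}.
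\end{proof}

\begin{proposition}\label{prlimit}
Let $U\in\cU$, and let $\fs\subset\ft_U$ be asymptotic and transversal. If $\xi\in G(\fs)$ is nonzero and lies in no member of $\cU$ properly contained in $U$, then $\xi\in\overline{Z(\cE)}$.
\end{proposition}

\begin{proof}
Choose a complement of $\fs$ contained in $U$, and let $g_j'$ be the component of $g_j$ in $\fs_\C$. For large $j$, the map $x\mapsto x+g_j'(x)$ has a holomorphic inverse on a smaller tube, commuting with the periods. After this change of variable we may assume that $g_j$ takes its values in $U_\C$. In the parametrization \eqref{eqasym} we then have $\omega_\kappa=d(x(\kappa))$ for $\kappa\in N_U$. By transversality, $\rho(N_U)=\dim N_U$.

Write $\xi\in x_0+\ft_{U,\Z}$ with $x_0\in\fs$. For $x\in\fs$ and $u\in\fs\cap U$, put
$$\xi_j(x,u)=\xi+u+g_j(x+x_0+u)-g_j(x)\in U_\C .$$
By \eqref{eqasym}, $\exp\xi_j(x,u)$ is a quotient of two points of $Y_j$. By Lemma \ref{lemleaves}(c), $E(\xi_j(x,u))=0$ for all $(V,E)\in\cE$ with $V\perp U$. Consequently $\xi_j(x,u)\in Z(\cE)$, provided that
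\begin{equation}\label{eqgeneric}
\ip{\xi_j(x,u)}{b}\ne0\quad\text{for all }b\in\mathcal B\text{ with }b\not\perp U.
\end{equation}
We shall show that none of the real analytic functions in \eqref{eqgeneric} vanishes identically. We can then choose $x_j$ and $u_j\to0$ satisfying \eqref{eqgeneric}, and $\xi_j(x_j,u_j)\to\xi$ as required.

Suppose that one of them vanishes identically, and put $\psi=\ip{g_j}{b}$. Then
$$\psi(x+x_0+u)-\psi(x)=-\ip{\xi+u}{b}.$$
Since $\psi$ is bounded, both sides are zero. So $b$ is orthogonal to $\xi$ and to $\fs\cap U$, and $\psi$ is invariant under $x_0$, under $\fs\cap U$ and under $q(\fs\cap\ft_{U,\Z})$. Define
$$H'=\{\gamma\in\Gamma_U:\gamma(\xi)=0\},\qquad H''=\{\gamma\in\Gamma_U:\gamma(\xi)\in\Q\},$$
and let $\fa\subset\ft_U$ be the annihilator of $H''$. By Kronecker's theorem, $\fa$ lies in the closure of $\Z x_0+q(\fs\cap\ft_{U,\Z})$. Thus $\fa\subset\fs$, and $\psi$ is invariant under $\fa$.

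The annihilator of $H'$ in $\ft_U$ is $\fa+\R\xi$, because $\xi$ is rational on $H''$. So the annihilator of $N(H')$ is $\fa+U$, and its intersection with $\fs$ is $\fa+(\fs\cap U)$. Along this last space, both $\psi$ and $x\mapsto x(b)$ are constant. Therefore $\omega_b=d(x(b)+\psi(x))$ lies in the span of the forms $\omega_\kappa$, $\kappa\in N(H')$, on an open piece of $Y_j$.

Lemma \ref{lemax} now gives $\xi\in U\cap H_{U,b}^\perp$. This is a member of $\cU$ properly contained in $U$, contrary to the hypothesis.
\end{proof}

\section{Proof of the theorem}

It remains to choose the asymptotic subspaces so that a single lattice fits all of them. The following lemma will turn a finite configuration into a linear map.

\begin{lemma}\label{lemweights}
Let $L_0\subset\R^d$ be a full-rank lattice. There are a finite set $F_0\subset L_0$, an integer $q_0\ge1$ and homomorphisms $\theta_x:L_0\to\Z$, for $x\in F_0$, such that:
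\begin{enumerate}
\item[(a)] $\sum_{x\in F_0}\theta_x(v)\,x=q_0v$ for all $v\in L_0$;
\item[(b)] for $U\in\cU$ and $v\in L_0\cap U$, the numbers $\theta_x(v)$ have sum zero on each coset of $U$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may take $L_0=\Z^d$, and we use a box spline. Let $v_1,\dots,v_l$ include a basis of each $L_0\cap U$. Let $\beta$ be the convolution of three copies of $1_{[0,1]^d}$ with the uniform probability measures on the segments $[0,v_i]$. Then $\beta\in C^1_c$, and $\sum_{x\in\Z^d}\beta(z-x)\,x$ differs from $z$ by a constant. So the real numbers $\theta_x(v)=\partial_v\beta(-x)$ satisfy (a) with $q_0=1$. They satisfy (b), since $\partial_{v_i}\beta=\beta_i-\beta_i(\cdot-v_i)$ with $\beta_i$ continuous and compactly supported. With the support fixed, (a) and (b) are linear equations with rational coefficients. Take a rational solution and clear denominators.
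\end{proof}

\begin{proposition}\label{prlattice}
There are transversal subspaces $\fs_U\in\mathcal S_U$, for $U\in\cU$, and a full-rank lattice $L_1\subset\R^d$ such that $L_1\cap U\subset G(\fs_U)$ for all $U\in\cU$.
\end{proposition}

\begin{proof}
Choose a full-rank lattice $L_0$ for which $\sum_{U\in\cU}\rank(L_0\cap U)$ is maximal, and apply Lemma \ref{lemweights} to it. Let $F_1$ be a finite set containing $F_0$, the origin and a basis of each $U\in\cU$.

A \emph{color} is a choice, for every $U\in\cU$, of an index in $\{1,\dots,C_U\}$ and a subspace in $\mathcal S_U$. There are finitely many colors. By Gallai's theorem \cite{GRS90}, there is a finite set $F\subset\R^d$ every coloring of which contains a monochromatic set $a+cF_1$ with $c>0$. Define
$$\cD=\{\xi\in(\R^d)^F:\ \xi_x-\xi_y\in U\text{ whenever }U\in\cU\text{ and }x-y\in U\}.$$

\medskip
\emph{Step 1: the set $X=\cD\cap A^F$ is large in $\cD$.}
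Choose $\epsilon$ such that the image of $A$ in each $\R^d/U$, $U\in\cU$, is $2\epsilon$-separated. Suppose that $\xi\in\cD$ and $|\xi_x-\lambda_x|<\epsilon$ with $\lambda_x\in A$ for all $x$. If $x-y\in U$, then $\dist(\lambda_x-\lambda_y,U)<2\epsilon$, so $\lambda_x-\lambda_y\in U$. Thus $(\lambda_x)\in X$, and Lemma \ref{lemsz} shows that $X$ is large.

\medskip
\emph{Step 2: a simultaneous degeneration.}
Let $\Gamma_\cD$ be generated by the functionals $\xi\mapsto\ip{\xi_x}{\gamma}$, for $x\in F$ and $\gamma\in\Gamma$. Then $\T_\cD\subset\T^F$ and $\ft_\cD\subset\ft^F$. If $x-y\in U$, the map $h\mapsto h_x-h_y$ sends $\ft_\cD$ to $\ft_U$ and $\ft_{\cD,\Z}$ to $\ft_{U,\Z}$.

Shrink $X$ so that the map
$$\xi\mapsto\bigl(\exp\xi,\ (p_U(\xi_x))_{x\in F,\,U\in\cU}\bigr)$$
is stable, and let $\cX$ be the Zariski closure of its image. Write the points of $\cX$ as $(z,(p_{x,U}))$, and let $w_{x,U}$ be $z_x$ divided by the first component of $p_{x,U}$. The evaluation $\xi\mapsto\xi_x$ sends $X$ onto a large subset of $A$. So $(w_{x,U},p_{x,U})$ maps $\cX$ dominantly to $W_U$. Consequently, outside a countable union of proper subvarieties of $\cX$, every $w_{x,U}$ lies on a leaf of $U$, namely the fiber over $p_{x,U}$. If $x-y\in U$, then on $\cX$ we have
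$$p_{x,U}=p_{y,U},\qquad w_{x,U}/w_{y,U}=z_x/z_y .$$

Apply Lemma \ref{lemcorner} to $X$ and $\cX$. It gives a transversal subspace $\fr\subset\ft_\cD$. Let $h\in\fr$ be the projection of a point of the cone, and take a corresponding sequence $\zeta_j$ outside the exceptional subvarieties. For each $U$, each class of $F$ modulo $U$ determines a sequence of leaves. Apply Lemma \ref{lemtrop} to these finitely many sequences in turn, and number the resulting affine subspaces. Color $x\in F$ by recording, for each $U$, the index and the direction of one of these subspaces which contains $\lim j^{-1}\Log w_{x,U}(\zeta_j)$. For this coloring $\chi$ we have:
\begin{equation}\label{eqcolor}
\parbox{0.8\textwidth}{if $\chi(x)=\chi(y)$ and $x-y\in U$, then $h_x-h_y$ belongs to the subspace of $\ft_U$ specified by this color.}
\end{equation}
For fixed $\chi$, condition \eqref{eqcolor} is linear in $h$. There are finitely many colorings, and the vectors $h$ fill an open subset of $\fr$. So one coloring $\chi$ satisfies \eqref{eqcolor} for all $h\in\fr$.

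\medskip
\emph{Step 3: the lattice.}
Let $a+cF_1\subset F$ be monochromatic for $\chi$, and let $\fs_U$ be the subspaces specified by its color. By \eqref{eqcolor}, every $\xi\in G(\fr)$ satisfies
\begin{equation}\label{eqdiff}
\xi_{a+cx}-\xi_{a+cy}\in G(\fs_U)\qquad(x,y\in F_1,\ x-y\in U).
\end{equation}
By \eqref{eqtrans}, $G(\fr)$ is cocompact in $\cD$. The map $x\mapsto R(x-a)/c$ belongs to $\cD$ for every $R$. So we can choose $\xi\in G(\fr)$ with
$$\xi_{a+cx}=Rx+O(1)\qquad(x\in F_1),$$
where the error is independent of $R$. Take $R$ large. Since $F_1$ contains $0$ and a basis of $U$, \eqref{eqdiff} shows that $G(\fs_U)$ spans $U$. Hence $\fs_U$ is transversal.

Define $\Phi(v)=\sum_{x\in F_0}\theta_x(v)\,\xi_{a+cx}$ for $v\in L_0$. By Lemma \ref{lemweights}(a), $\Phi(v)=q_0Rv+O(|v|)$. So $\Phi$ extends to an invertible linear map of $\R^d$. By Lemma \ref{lemweights}(b) and \eqref{eqdiff},
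$$\Phi(L_0\cap U)\subset G(\fs_U)\subset U\qquad(U\in\cU).$$
The maximality of $L_0$ forces $\Phi(L_0\cap U)$ to have finite index in $\Phi(L_0)\cap U$, for every $U$. If $q$ is a common multiple of these indices, the lattice $L_1=q\Phi(L_0)$ has the required property.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thcore}]
Let $L_1$ be given by Proposition \ref{prlattice}. We have $0\in\Lambda-\Lambda\subset Z(\cE)$. If $\xi\in L_1$ is nonzero, let $U$ be a minimal member of $\cU$ containing $\xi$. Then $\xi\in G(\fs_U)$, and $\xi\in\overline{Z(\cE)}$ by Proposition \ref{prlimit}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thequiv} and \ref{thmain}]
Assume (i). By Theorems \ref{thred} and \ref{thcore} and by continuity, $\widehat{1_\Omega}$ vanishes on $L_1\setminus\{0\}$ for some full-rank lattice $L_1$. Let $L$ be the dual lattice. All the nonconstant Fourier coefficients of the periodic function $\sum_{l\in L}1_\Omega(\cdot-l)$ vanish. So this function is constant almost everywhere, which is (iii).

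Assume (iii), with multiplicity $k$. For almost every $x$, the set $\Omega\cap(x+L)$ has $k$ points. Ordering them lexicographically splits $\Omega$ into $k$ measurable fundamental domains of $L$. The dual lattice is a spectrum of each of them, which gives (ii).

Assume (ii). A common spectrum of the pieces is orthogonal for $\Omega$, and it has positive density by Landau's theorem \cite{Lan67}. This gives (i). Finally, a spectral set satisfies (ii) with one piece, so Theorem \ref{thmain} follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corprod}]
A spectrum of $\Omega\times\Sigma$ has positive density. Choose $\epsilon>0$ such that $\widehat{1_\Sigma}$ has no zero in $[-\epsilon,\epsilon]^{d'}$. For large $R$, there is a cube $Q\subset\R^{d'}$ of side $\epsilon$ such that $[0,R]^d\times Q$ contains at least $cR^d$ points of the spectrum, with $c>0$ independent of $R$. Their projections to $\R^d$ are distinct and form an orthogonal set for $\Omega$. Theorem \ref{thequiv} applies.
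\end{proof}

\begin{thebibliography}{FMM06}

\bibitem[Ax71]{Ax71} J. Ax, \emph{On Schanuel's conjectures}, Ann. of Math. 93 (1971), 252--268.

\bibitem[Ber71]{Ber71} G. M. Bergman, \emph{The logarithmic limit-set of an algebraic variety}, Trans. Amer. Math. Soc. 157 (1971), 459--469.

\bibitem[BG84]{BG84} R. Bieri and J. R. J. Groves, \emph{The geometry of the set of characters induced by valuations}, J. Reine Angew. Math. 347 (1984), 168--195.

\bibitem[Bol94]{Bol94} U. Bolle, \emph{On multiple tiles in $E^2$}, in: Intuitive Geometry, Colloq. Math. Soc. J\'anos Bolyai 63, 1994, 39--43.

\bibitem[BM11]{BM11} D. Bose and S. Madan, \emph{Spectrum is periodic for $n$-intervals}, J. Funct. Anal. 260 (2011), 308--325.

\bibitem[CP18]{CP18} M. Czapla and W. Paw{\l}ucki, \emph{Strict $C^1$-triangulations in o-minimal structures}, Topol. Methods Nonlinear Anal. 52 (2018), 739--747.

\bibitem[Del71]{Del71} P. Deligne, \emph{Th\'eorie de Hodge II}, Publ. Math. IH\'ES 40 (1971), 5--57.

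\bibitem[vdD98]{vdD98} L. van den Dries, \emph{Tame Topology and O-minimal Structures}, Cambridge University Press, 1998.

\bibitem[DM96]{DM96} L. van den Dries and C. Miller, \emph{Geometric categories and o-minimal structures}, Duke Math. J. 84 (1996), 497--540.

\bibitem[DHL19]{DHL19} D. E. Dutkay, J. Haussermann and C.-K. Lai, \emph{Hadamard triples generate self-affine spectral measures}, Trans. Amer. Math. Soc. 371 (2019), 1439--1481.

\bibitem[DL14]{DL14} D. E. Dutkay and C.-K. Lai, \emph{Uniformity of measures with Fourier frames}, Adv. Math. 252 (2014), 684--707.

\bibitem[FMM06]{FMM06} B. Farkas, M. Matolcsi and P. M\'ora, \emph{On Fuglede's conjecture and the existence of universal spectra}, J. Fourier Anal. Appl. 12 (2006), 483--494.

\bibitem[Fug74]{Fug74} B. Fuglede, \emph{Commuting self-adjoint partial differential operators and a group theoretic problem}, J. Funct. Anal. 16 (1974), 101--121.

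\bibitem[FK78]{FK78} H. Furstenberg and Y. Katznelson, \emph{An ergodic Szemer\'edi theorem for commuting transformations}, J. Analyse Math. 34 (1978), 275--291.

\bibitem[Gal23]{Gal23} F. Gallinaro, \emph{Exponential sums equations and tropical geometry}, Selecta Math. 29 (2023).

\bibitem[GRS90]{GRS90} R. L. Graham, B. L. Rothschild and J. H. Spencer, \emph{Ramsey Theory}, second edition, Wiley, 1990.

\bibitem[GL17]{GL17} R. Greenfeld and N. Lev, \emph{Fuglede's spectral set conjecture for convex polytopes}, Anal. PDE 10 (2017), 1497--1538.

\bibitem[IK13]{IK13} A. Iosevich and M. N. Kolountzakis, \emph{Periodicity of the spectrum in dimension one}, Anal. PDE 6 (2013), 819--827.

\bibitem[JP98]{JP98} P. E. T. Jorgensen and S. Pedersen, \emph{Dense analytic subspaces in fractal $L^2$-spaces}, J. Analyse Math. 75 (1998), 185--228.

\bibitem[KM06]{KM06} M. N. Kolountzakis and M. Matolcsi, \emph{Complex Hadamard matrices and the spectral set conjecture}, Collect. Math., Vol. Extra (2006), 281--291.

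\bibitem[KP02]{KP02} M. N. Kolountzakis and M. Papadimitrakis, \emph{A class of non-convex polytopes that admit no orthonormal basis of exponentials}, Illinois J. Math. 46 (2002), 1227--1232.

\bibitem[{\L}W02]{LW02} I. {\L}aba and Y. Wang, \emph{On spectral Cantor measures}, J. Funct. Anal. 193 (2002), 409--420.

\bibitem[Lan67]{Lan67} H. J. Landau, \emph{Necessary density conditions for sampling and interpolation of certain entire functions}, Acta Math. 117 (1967), 37--52.

\bibitem[LL21]{LL21} N. Lev and B. Liu, \emph{Spectrality of polytopes and equidecomposability by translations}, Int. Math. Res. Not. (2021).

\bibitem[LM22]{LM22} N. Lev and M. Matolcsi, \emph{The Fuglede conjecture for convex domains is true in all dimensions}, Acta Math. 228 (2022), 385--420.

\bibitem[Tao04]{Tao04} T. Tao, \emph{Fuglede's conjecture is false in 5 and higher dimensions}, Math. Res. Lett. 11 (2004), 251--258.

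\bibitem[YC04]{YC04} Y. Yomdin and G. Comte, \emph{Tame Geometry with Application in Smooth Analysis}, Lecture Notes in Math. 1834, Springer, 2004.

\bibitem[Zha26]{Zha26} T. Zhang, \emph{Both directions of Fuglede's conjecture fail in dimension two}, preprint, arXiv:2607.15632.

\bibitem[Zil02]{Zil02} B. Zilber, \emph{Exponential sums equations and the Schanuel conjecture}, J. London Math. Soc. 65 (2002), 27--44.

\end{thebibliography}

\end{document}
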